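\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks]{hyperref}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}\newcommand{\bP}{\mathbb P}\newcommand{\bQ}{\mathbb Q}
\newcommand{\bC}{\mathbb C}\newcommand{\Fbar}{\overline{\mathcal F}_\Phi}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\PGL}{PGL}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
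\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\title{Projective moduli of Fano fibrations over curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct projective moduli spaces for Fano fibrations over curves with K-stable general fiber. No auxiliary divisor is chosen, special fibers may be K-unstable, and the boundary parametrizes flat Fano fibrations over twisted curves. We also show that log Calabi--Yau fibrations over surfaces have no proper moduli space with the analogous flat boundary.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The minimal model program turns every uniruled variety into a Fano fibration $X\to Z$. When $Z$ is a point, K-stability provides projective moduli spaces \cite{Xu25}. The next case is that of a curve, and it contains the del Pezzo fibrations of threefold geometry. Such a fibration is usually not a map to the K-moduli stack, because its special fibers can be K-unstable, reducible or non-reduced.

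Inchiostro and Zhao \cite{IZ26} constructed projective moduli spaces of log Calabi--Yau fibrations over curves, with flat fibrations on the boundary. A Fano fibration enters their theory after one chooses a divisor on $X$. The moduli space then parametrizes that divisor as well, and the limits depend on it. They also ask whether their theory extends to bases of higher dimension.

This paper has two main results. The first is a projective moduli space for the Fano fibrations themselves, in every dimension. The second shows that the theory of \cite{IZ26} cannot be extended to surfaces if the boundary is to remain flat.

\subsection{Stable Fano fibrations}
Fix the dimension $n$ and the anticanonical volume $v$ of the fibers. Let $\cM$ be the reduced closure of the K-stable locus $\cM^s$ in the K-moduli stack, and let $M$ be its good moduli space. For a Fano fibration $f\colon X\to C$, consider the normalized CM $\bQ$-line bundle
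\[
\lambda=-\frac{f_*\big((-K_{X/C})^{n+1}\big)}{(n+1)v}.
\]
If the general fiber lies in $\cM$, then $\lambda$ is the pullback of the corresponding class on $M$ plus a divisor $\sum_p h_p[p]$. We call $h_p$ the \emph{height} at $p$. It is non-negative, and it vanishes exactly when the fiber over $p$ is K-semistable (Proposition~\ref{prop:height}).

In a degeneration, a whole component of the curve can acquire strictly K-semistable fibers. To treat such components we use the Kirwan blow-up $\cW\to\cM$. This is a proper Deligne--Mumford stack which contains $\cM^s$ as the complement of a Cartier divisor $\cE$; see \S\ref{ss:kirwan}. Let $\cY\to\cW$ be the pullback of the universal family.

\begin{defn}\label{def:main}
Fix a rational number $c>1$. A \emph{stable Fano fibration} consists of a flat projective morphism $f\colon\cX\to\cC$ to a twisted nodal curve, a line bundle $T$ on $\cC$, and a homomorphism $u\colon T\to\cO_\cC$, subject to the following.
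\begin{itemize}
\item[(Fano)] $-K_{\cX}$ is $\bQ$-Cartier and $f$-ample, and $\cX$ is klt over the smooth locus of $\cC$.
\item[(Qmap)] On the complement $U$ of finitely many smooth points, we are given a representable morphism $\phi\colon U\to\cW$ and isomorphisms
\[
\cX|_U\simeq\phi^*\cY,\qquad (T\xrightarrow{u}\cO)|_U\simeq\phi^*\big(\cO(-\cE)\to\cO\big).
\]
\item[(Sing)] $c\,h_p<1$ for every smooth point $p\in\cC$.
\item[(Stab)] $\omega_\cC+(c+\epsilon)\lambda+\epsilon^2T$ is ample for $0<\epsilon\ll1$.
\end{itemize}
We call $T$, $u$ and the data in (Qmap) a \emph{Kirwan structure}; shrinking $U$ does not change it. The \emph{numerical invariant} is $\Phi=(n,v,g,d,c)$, where $g$ is the genus of $\cC$ and $d=\deg\lambda$.
\end{defn}

The fibration is \emph{non-degenerate} if $\cC$ is smooth and $u$ is an isomorphism. The Kirwan structure then carries no information. Thus a non-degenerate stable Fano fibration is just a klt Fano fibration $X\to C$ with K-stable general fiber such that
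\[
c\,h_p<1\ \text{ for all }p,\qquad 2g-2+cd\ge0,\qquad (g,d)\ne(1,0).
\]
Following \cite{IZ26}, a stable Fano fibration is \emph{of non-degenerate type} if it is the special member of a family over a smooth pointed curve whose other members are stable and non-degenerate.

\begin{thm}\label{thm:main}
For every $\Phi$ there is a reduced proper Deligne--Mumford stack $\Fbar$ parametrizing stable Fano fibrations of non-degenerate type with numerical invariant $\Phi$. Its coarse moduli space is projective, and the non-degenerate fibrations form a dense open substack.
\end{thm}

Every total space on the boundary is semi-log canonical. The Kirwan structure is extra information only if some component of $\cC$ has strictly K-semistable general fiber. Otherwise $u$ is injective, and it is an isomorphism because $\deg T=0$.

Our second result concerns higher-dimensional bases. A \emph{flat limit} is a flat fibration over a semi-log canonical orbifold, with semi-log canonical total pair and KSBA-stable general fibers (Definition~\ref{def:flat}). All the limits in \cite{IZ26} have these properties.

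\begin{thm}\label{thm:surfaces}
There is a one-parameter family of klt log Calabi--Yau fibrations
\[
\big(\bP^2\times\bP^1,\tfrac{2}{33}D_t\big)\longrightarrow\bP^2,
\]
with a fiberwise action of a finite group, which has no equivariant flat limit after any base change. Here $D_t$ is reduced and has no vertical component, and the log canonical class is the pullback of an ample class.

Consequently, no proper Deligne--Mumford stack parametrizes these fibrations, with their automorphisms, and has only flat limits on its boundary. The same is true of finite type stacks with affine diagonal and a proper good moduli space.
\end{thm}

\subsection{Stability conditions}
Condition (Sing) comes from an extension theorem, which is the main new ingredient of the paper (Theorem~\ref{thm:extension}). Take a Fano fibration over a punctured smooth surface whose fibers are K-semistable along a smooth curve through the puncture. If the height that accumulates at the puncture is less than $1$, then the fibration extends to a flat Fano fibration with klt total space. This allows us to contract rational tails of small CM degree, and (Stab) says that all such tails have been contracted.

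Birationally, (Sing) is no restriction. If $c$ is close to $1$, in terms of $n$ and $v$ only, then every K-stable Fano variety over $\bC(C)$ has a model satisfying it (Proposition~\ref{prop:model}). For $g\ge2$ this model is always stable. For $g=0$ and $0<d<2$ one can take $c=2/d$, and stability then says that each point carries less than half of the CM degree.

Theorem~\ref{thm:main} does not cover fibrations whose general fiber is K-unstable, and it includes those with strictly K-semistable general fiber only as limits. As in \cite{IZ26}, we describe the moduli functor on reduced bases.

\subsection{Comparison with existing moduli theories}
\subsubsection{Moduli of maps}
Twisted stable maps \cite{AV02} require a Deligne--Mumford target, and quasimaps \cite{CKM14} require a GIT presentation. Di Lorenzo and Inchiostro \cite{DI24} compactify maps to quotient stacks with a properly stable point. Our Kirwan structures are a variant of their extended weighted blow-ups. With target $\cM$, their theory concerns fibrations all of whose fibers are K-semistable. To admit K-unstable fibers one would need a suitable enlargement of $\cM$, and Theorem~\ref{thm:extension} takes its place. For weighted quasimaps to projective varieties, see \cite{HM26}.

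\subsubsection{Moduli of Calabi--Yau fibrations}
We take from \cite{ISZ25,IZ26} the plan of passing to a twisted stable limit and then running a minimal model program on the base. There the total space follows the base by the canonical bundle formula and a relative log canonical model. Here there is no boundary divisor, and what must be constructed is a relative \emph{anti}canonical model. Our non-degenerate locus is a Fano counterpart of the moduli of K-stable Calabi--Yau fibrations in \cite{HH25}.

\subsubsection{Stability of Fano fibrations}
Stability has been used to select good models of a given fibration in \cite{Kol97,AFK22}. Dervan and Sektnan \cite{DS21} introduced a stability condition with a view to moduli of fibrations, and Hattori \cite{Hat22} related it to singularities. We do not use these notions. The inequality $h_p\ge0$ is a case of CM minimization \cite{LX14,Hat24}. Equivariant extension theorems over special punctured surfaces are known for K-semistable families \cite{ABHX20}.

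\subsection{Outline of the paper}
Section~\ref{sec:prelim} proves an inequality for arbitrary lattices in the anticanonical ring, using the basis type divisors of \cite{FO18}. Its point is that it applies before finite generation is known. Section~\ref{sec:fib} gives basic properties of stable Fano fibrations. Section~\ref{sec:proper} proves the extension theorem and the valuative criteria, and Section~\ref{sec:bounded} proves boundedness. Section~\ref{sec:stack} constructs the stack. Section~\ref{sec:proj} obtains an ample line bundle by combining a semiample class on the family of curves with a determinant of cohomology. Section~\ref{sec:surfaces} proves Theorem~\ref{thm:surfaces} and is independent of the rest.

\subsection*{Conventions}
We work over $\bC$, and parameter schemes are of finite type. Fano varieties are klt. Unpointed twisted curves are balanced and have stack structure only at nodes. We write $\bQ$-line bundles additively and denote log discrepancies by $A$. The integers $m$ and $k$ are positive and sufficiently divisible.

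\section{Preliminaries}\label{sec:prelim}

\subsection{K-moduli and the Kirwan blow-up}\label{ss:kirwan}
For a flat projective morphism $f\colon X\to S$ of relative dimension $n$ with an $f$-ample line bundle $L$, there is a functorial expansion \cite{KM76}
\begin{equation}\label{eq:KM}
\det f_*L^{\otimes j}\simeq\sum_{i=0}^{n+1}\binom ji\lambda_i\qquad(j\gg0).
\end{equation}
If $L=\cO(-rK_{X/S})$, then $\lambda=-\lambda_{n+1}/((n+1)vr^{n+1})$.

The stack $\cM$ is of finite type, $M$ is projective, and $\lambda$ descends to an ample class on $M$; see \cite{Xu25}. A Fano variety is K-semistable if and only if $\delta\ge1$, and K-stable if and only if $\delta>1$ \cite{FO18,BJ20,LXZ22}. Since $\delta$ is lower semicontinuous \cite{BL22} and $\cM^s$ is Noetherian, we have $\delta\ge\delta_0$ on $\cM^s$ for some $\delta_0>1$.

By \cite[Theorem 2.11 and Proposition 3.4]{ER21}, a canonical sequence of saturated blow-ups gives a representable morphism $\cW\to\cM$ which is an isomorphism over $\cM^s$. The stack $\cW$ is reduced, proper and Deligne--Mumford, and its coarse space $W$ is projective. A suitable positive combination $\cE$ of the total transforms of the exceptional divisors has support $\cW\setminus\cM^s$, and $-\cE$ is ample over $M$. We fix $\cE$, and a rational $\epsilon_0>0$ such that $\theta=\lambda-\epsilon_0\cE$ is ample on $W$.

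A rational map from a smooth curve to $\cW$ extends to a representable map from a root stack \cite[Theorem 3.1]{BV24}. The stack of pointed twisted stable maps to $\cW$ with fixed invariants is proper and Deligne--Mumford, and is quasi-finite over the stack of stable maps to $W$ \cite[Theorem 1.4.1]{AV02}.

\subsection{Heights of lattices}\label{ss:lattices}
Let $R$ be the local ring of a smooth curve at a closed point, with uniformizer $t$ and fraction field $F$, and let $Y_F\in\cM(F)$. Over a DVR $R'$ in a finite extension of $F$, it extends to a family $Y\in\cM(R')$ \cite[Theorem A.8]{AHH23}. Denote the special fiber by $Y_0$, and normalize $\ord$ by $\ord t=1$.

Put $V_m=H^0(Y_F,-mK)$ and $N_m=\dim V_m$. Given an $R$-lattice $\Lambda\subset V_m$, let $(a_{ij})$ express a basis of $\Lambda$ in an $R'$-basis of $H^0(Y,-mK_{Y/R'})$, and set
\[
h(\Lambda)=\frac{\ord\det(a_{ij})}{mN_m}.
\]

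Let $w$ be a divisorial valuation of the function field of $Y_F$ which is non-negative on $R$. Extend it to $Y$ and put $\alpha(w)=A_{Y,Y_0}(w)\ge0$. If $w(t)=0$, then $\alpha(w)>0$. A non-zero $e\in V_m$ gives a rational section $e\,(dt)^{-m}$ of $-mK_Z$ on any smooth model $Z$. The log discrepancy $a_w(e)$ of $w$ for the sub-pair $(Z,\frac1m\dv e)$ does not depend on $Z$. Since $dt/t$ generates the log canonical sheaves of both $R$ and $R'$,
\begin{equation}\label{eq:aw}
a_w(e)=\alpha(w)+w(t)-\tfrac1m w_Y(e),
\end{equation}
where $w_Y(e)$ is the order of $e$ as a rational section of $-mK_{Y/R'}$. For a basis $\mathbf e=(e_j)$, let $a_w(\mathbf e)$ be the average of the $a_w(e_j)$.

Let $\delta_m$ be the largest number $\le1$ such that $(Y_0,\frac{\delta_m}{mN_m}\sum\dv y_i)$ is lc for every basis $(y_i)$ of $H^0(Y_0,-mK)$. Since $Y_0$ is K-semistable, $\delta_m\to1$ \cite[Theorems A and B]{BJ20}.

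\begin{lem}\label{lem:key}
For every basis $\mathbf e$ of every lattice $\Lambda\subset V_m$,
\[
a_w(\mathbf e)\ \ge\ \big(1-h(\Lambda)\big)w(t)-(\delta_m^{-1}-1)\,\alpha(w).
\]
\end{lem}

\begin{proof}
An $R'$-basis $(y_i)$ of $H^0(Y,-mK_{Y/R'})$ restricts to a basis on $Y_0$. Inversion of adjunction therefore gives
\begin{equation}\label{eq:basis}
\sum_i w_Y(y_i)\le mN_m\,\delta_m^{-1}\alpha(w).
\end{equation}
The left side takes discrete values, so some basis maximizes it. We claim that for this basis $w_Y(\sum b_iy_i)=\min_i w_Y(b_iy_i)$ for all scalars $b_i$. If this fails, discard the terms which do not attain the minimum, and choose a remaining index $j$ with $\ord b_j$ minimal. Replacing $y_j$ by $\sum(b_i/b_j)y_i$ gives an $R'$-basis with a larger sum, a contradiction.

Write $e_j=\sum_i a_{ij}y_i$. Some permutation $\pi$ satisfies $\sum_j w(a_{\pi(j)j})\le w(\det(a_{ij}))$. By the claim,
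\[
\sum_j w_Y(e_j)\le\sum_j\big(w(a_{\pi(j)j})+w_Y(y_{\pi(j)})\big)\le mN_m\,h(\Lambda)\,w(t)+\sum_i w_Y(y_i).
\]
Now apply \eqref{eq:basis} and \eqref{eq:aw}.
\end{proof}

Let $X\to\Spec R$ be a normal projective model of $Y_F$ with $-K_X$ ample and $\bQ$-Cartier, and put $\Lambda_m=H^0(X,-mK_{X/R})$. Sections of $k\lambda$ on $M$ pull back to rational sections of $k\lambda_X$, and their minimal order is $kh$, where $h$ is the height of $X$. The same sections generate $k\lambda_Y$. Comparing the leading terms of \eqref{eq:KM} for $X$ and $Y$ gives
\begin{equation}\label{eq:limit}
h=\lim_{m\to\infty}h(\Lambda_m).
\end{equation}

\begin{prop}\label{prop:height}
We have $h\ge0$ and $A_X(w)\ge(1-h)w(t)$ for every $w$. Moreover, $h=0$ if and only if the special fiber $X_0$ is a K-semistable Fano variety.
\end{prop}

\begin{proof}
For a basis $\mathbf e$ of $\Lambda_m$, the divisor $D_{\mathbf e}=\frac1{mN_m}\sum\dv_Xe_j$ is effective, and $a_w(\mathbf e)=A_X(w)-w(D_{\mathbf e})$. By Lemma~\ref{lem:key},
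\begin{equation}\label{eq:S}
0\le\limsup_m\,\sup_{\mathbf e}w(D_{\mathbf e})\le A_X(w)-(1-h)w(t).
\end{equation}
Taking for $w$ a component of $X_0$ shows that $h\ge0$. If $X_0$ is K-semistable, we may take $Y=X$, so $h=0$.

Suppose that $h=0$. The right side of \eqref{eq:S} is $A_{X,X_0}(w)$, so $(X,X_0)$ is lc. Let the center of $w$ be a proper closed subset of $X_0$. Choose $e_0\in\Lambda_{m_0}$ vanishing on that center but not on all of $X_0$. For $m=2jm_0\gg0$, the image of $e_0^j\Lambda_{m/2}$ in $\Lambda_m/t\Lambda_m$ has dimension at least a fixed positive fraction of $N_m$. Completing it to a basis shows that the middle term of \eqref{eq:S} is positive. Hence $X_0$ is irreducible, $(X,X_0)$ is plt, and $X_0$ is a Fano variety.

If $X_0$ is not K-semistable, then by \cite{Fuj19} there is a prime divisor $G$ over $X_0$ with $A_{X_0}(G)<S(G)$ whose filtration of the anticanonical ring has finitely generated Rees algebra. Here $S(G)$ is the limit of the normalized average vanishing orders of bases compatible with the filtration. Take a log resolution of $(X,X_0)$ on which $G$ is a divisor in the strict transform $X_0'$. At the generic point of $G$, write $G=X_0'\cap G'$ transversally, with the crepant boundary supported on $X_0'+G'$. Let $w_N$ be the monomial valuation with weights $(N,1)$. Then
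\[
A_{X,X_0}(w_N)=A_{X_0}(G),\qquad w_N(e)\ge\min\{N,\ord_G(e|_{X_0})\}\quad(e\in\Lambda_m).
\]
Lift the generators of the Rees algebra to $X$, and take $N$ larger than their orders along $G$. In each degree there is a compatible basis consisting of monomials in the generators. The lifts of these bases show that the middle term of \eqref{eq:S} for $w_N$ is at least $S(G)$. This is a contradiction.
\end{proof}

\section{Stable Fano fibrations over curves}\label{sec:fib}

\subsection{Families of stable Fano fibrations}
\begin{defn}\label{def:family}
A \emph{family of stable Fano fibrations} over a reduced scheme $S$ consists of a twisted curve $\cC\to S$, a flat projective morphism $\cX\to\cC$ with $K_{\cX/S}$ $\bQ$-Cartier, and a Kirwan structure, such that every closed fiber satisfies Definition~\ref{def:main}. The open set $U$ must contain the nodes and generic points of all fibers of $\cC\to S$.
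\end{defn}

Such a family is locally stable over $S$, so the sheaves $\cO(mK_{\cX/S})$ commute with base change \cite[Definition--Theorem 3.1]{Kol23}. The complement of $U$ is locally contained in a relative Cartier divisor. We can therefore extend sections across it with the next lemma.

\begin{lem}\label{lem:poles}
Let $Z\to S$ be flat with $S$ reduced, and let $P\subset Z$ be a relative Cartier divisor. Let $V$ be a vector bundle on $Z$. A section of $V$ on $Z\setminus P$ extends to $Z$ if it extends on every closed fiber.
\end{lem}

\begin{proof}
For $j\gg0$ its polar part is a section of the $S$-flat sheaf $V(jP)/V$. This section vanishes on all closed fibers, so it is zero.
\end{proof}

\begin{exa}
For cubic surfaces, $(n+1)v=9$. A general pencil has $(-K_{X/\bP^1})^3=-8$, so $\deg\lambda=8/9$. The pencil $xF+yG=0$ defines a fibration over $\mathbb A^2\setminus\{0\}$, and it extends to the flat Fano fibration
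\[
\{F=yw,\ G=-xw\}\subset\mathbb A^2\times\bP(1,1,1,1,3).
\]
The new fiber is the cone over the base curve $F=G=0$. Along a general line through the origin it has height $8/9$.
\end{exa}

\subsection{Properties of stable Fano fibrations}
Given a Kirwan structure, put $\theta=\lambda+\epsilon_0T$. On $U$ this is the pullback of the class $\theta$ on $W$. Let $\sigma$ and $s$ be bases of the very ample systems $H^0(M,k\lambda)$ and $H^0(W,k\theta)$. They give rational sections of $k\lambda$ and $k\theta$ on $\cC$. At a smooth point $p$ the minimal order of $\sigma$ is $kh_p$, and we denote that of $s$ by $k\ell_p$. For each component $\Gamma\subset\cC$,
\begin{equation}\label{eq:degree}
\deg_\Gamma\lambda=\deg_\lambda(\Gamma\to M)+\sum_{p\in\Gamma}h_p,\qquad
\deg_\Gamma\theta=\deg_\theta(\Gamma\to W)+\sum_{p\in\Gamma}\ell_p .
\end{equation}

\begin{lem}\label{lem:ell}
On a non-degenerate fibration, $\ell_p\ge0$, with equality if and only if the fiber over $p$ is K-stable. On a fibration of non-degenerate type, $\ell_p\ge0$. Hence $\lambda$ and $\theta$ are nef of degree $d$.
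\end{lem}

\begin{proof}
In the non-degenerate case, extend $\phi$ over a root stack at $p$, and let $e_p\ge0$ be the order of $\phi^*\cE$ there. Since $T=\cO$, we have $\ell_p=h_p+\epsilon_0e_p$. If $\ell_p=0$, then the fiber is K-semistable by Proposition~\ref{prop:height}. It has the same image in $M$ as a K-stable variety, so it is K-stable. The converse is clear.

In a one-parameter degeneration, the sections $s$ are therefore regular outside finitely many smooth points of the total surface. So they are regular everywhere.
\end{proof}

Let $C$ be the coarse curve of a stable Fano fibration of non-degenerate type. For small rational $\epsilon>0$ write $(c+\epsilon)\lambda+\epsilon^2T=a\lambda+b\theta$. Then $a,b>0$, the class $\omega_C+a\lambda+b\theta$ is ample, and $ah_p+b\ell_p<1$ at every smooth point. Take general members $D_1,\dots,D_r$ and $D'_1,\dots,D'_r$ of the linear systems spanned by $\sigma$ and $s$, and put
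\begin{equation}\label{eq:Delta}
\Delta=\frac a{kr}\sum_iD_i+\frac b{kr}\sum_iD_i'.
\end{equation}
For $r\gg0$ this divisor avoids the nodes and has coefficients less than $1$. Thus $(C,\Delta)$ is a weighted stable curve in the sense of \cite{Has03}.

\begin{prop}\label{prop:model}
Let $C$ be a smooth projective curve. Every $Y_F\in\cM^s(\bC(C))$ is the generic fiber of a klt Fano fibration over $C$ with heights $h_p=1-1/r_p$, where the integers $r_p$ are bounded in terms of $n$ and $v$.
\end{prop}

\begin{proof}
We use the quotient model, as in \cite{BIS25}. Extend the classifying map to a representable map $\phi\colon\cC'\to\cW$ from a root stack with orders $r_p$. These are bounded by the orders of the stabilizers of $\cW$. Let $X$ be the coarse space of $\phi^*\cY$. The stabilizers act faithfully on the fibers, so $\phi^*\cY\to X$ is \'etale in codimension one. Hence $X$ is klt, and $K_{X/C}$ pulls back to $K_{\phi^*\cY/\cC'}$ plus the pullback of $\sum(1-1/r_p)[p]$. It follows that $\lambda_X=\phi^*\lambda+\sum(1-1/r_p)[p]$.
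\end{proof}

\section{The valuative criterion of properness}\label{sec:proper}

\subsection{Extension across a point}
Let $S$ be a smooth surface, $S_0\subset S$ a smooth curve, and $p\in S_0$. Put $S^\circ=S\setminus\{p\}$. Let $X^\circ\to S^\circ$ be flat and projective with connected fibers, with $X^\circ$ normal and $-K_{X^\circ}$ relatively ample and $\bQ$-Cartier. Assume that the fibers over $S_0\setminus\{p\}$ lie in $\cM$. The $\bQ$-line bundle $\lambda$ extends uniquely to $S$. Let $kh$ be the minimal order at $p$ of the rational sections $\sigma$ of $k\lambda|_{S_0}$.

\begin{thm}[Extension]\label{thm:extension}
If $h<1$, then $X^\circ$ extends to a flat projective morphism $f\colon X\to S$ with $X$ normal and $-K_X$ $f$-ample and $\bQ$-Cartier. The pair $(X,f^*S_0)$ is plt near $f^{-1}(p)$, and the restriction of $f$ over $S_0$ is a klt Fano fibration of height $h$ at $p$.
\end{thm}

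\begin{proof}
We shrink $S$ around $p$ freely. In particular $S$ is affine, $K_S$ is trivial and $S_0$ is principal. The direct image of $\cO(-mK_{X^\circ})$ extends to a reflexive sheaf $E_m$ on $S$, which is locally free because $S$ is a smooth surface. Its restriction to $R=\cO_{S_0,p}$ is a lattice $\Lambda_m$ as in \S\ref{ss:lattices}. The isomorphism \eqref{eq:KM} extends across $p$, so $h(\Lambda_m)\to h$ as in \eqref{eq:limit}.

\smallskip
\noindent\textbf{Step 1.} \emph{Construct a boundary.}
Fix $m_0$ such that $-m_0K$ is relatively very ample on $X^\circ$ and on the family $Y$ of \S\ref{ss:lattices}. Choose a positive integer $q$ with $t^{qm_0}H^0(Y,-m_0K)\subset\Lambda_{m_0}\otimes R'$. By \eqref{eq:aw}, for each $w$ there is $e\in\Lambda_{m_0}$ with
\begin{equation}\label{eq:free}
a_w(e)\ge\alpha(w)+(1-q)w(t).
\end{equation}
Since $h<1$, we can choose first a rational $\eta\in(0,1)$ and then $m$ so that
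\begin{equation}\label{eq:choice}
(1-\eta)h(\Lambda_m)+\eta q<1,\qquad \delta_m>1-\eta .
\end{equation}
Let $\mathbf e=(e_j)$ be a basis of $E_m$.

Let $f'\colon X'\to S$ be a projective resolution of the closure of $X^\circ$ in $\bP(E_{m_0})$. Call a prime divisor of $X'$ \emph{negligible} if it maps to $p$ or is exceptional over $X^\circ$. Every effective integral divisor $P$ with negligible components satisfies
\begin{equation}\label{eq:negligible}
f'_*\cO_{X'}(P)=\cO_S .
\end{equation}
Sections of $E_m$ are rational sections of $-mK_{X'}$. Put $D=\frac1{mN_m}\sum\dv_{X'}e_j$ and $H=\frac1{m_0}\cO(1)|_{X'}$. There is a $\bQ$-divisor $G$ such that the divisors of sections of $E_{m_0}$ are $m_0G$ plus members of a free subsystem of $|m_0H|$. Define
\[
\Delta'=(1-\eta)D+\eta G+f'^*S_0 .
\]
We may assume that the union of the supports of $D$, $G$, $f'^*S_0$ and the negligible divisors has simple normal crossings. The class $-(K_{X'}+\Delta')\sim_\bQ\eta H$ is nef and big over $S$. Only negligible divisors have negative coefficients in $\Delta'$. The strict transform $Z$ of $X^\circ|_{S_0}$ has coefficient $1$.

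\smallskip
\noindent\textbf{Step 2.} \emph{Every other coefficient of $\Delta'$ is less than $1$.}
By adjunction, if a section $e$ of $E_m$ does not vanish on $Z$, its restriction is a rational section of $-mK_Z$ with divisor $\big(\dv_{X'}e+m(f'^*S_0-Z)\big)|_Z$. Put $\Delta_Z=(\Delta'-Z)|_Z$. It follows that
\[
A_{Z,\Delta_Z}(w)\ge(1-\eta)\,a_w(\mathbf e)+\eta\,a_w(e)\qquad\text{for all }0\ne e\in\Lambda_{m_0}.
\]
Lemma~\ref{lem:key} and \eqref{eq:free} give
\[
A_{Z,\Delta_Z}(w)\ge\big(1-(1-\eta)h(\Lambda_m)-\eta q\big)w(t)+\Big(1-\frac{1-\eta}{\delta_m}\Big)\alpha(w).
\]
This is positive by \eqref{eq:choice}. So every other component of $\Delta'$ which meets $Z$ has coefficient less than $1$.

We now use the Koll\'ar--Shokurov connectedness argument. Write $\lfloor\Delta'\rfloor=Z+N-P$, with $N$ and $P$ effective and without common components. We have shown that $N\cap Z=\emptyset$. Kawamata--Viehweg vanishing gives $R^1f'_*\cO(P-Z-N)=0$. By \eqref{eq:negligible} there is a surjection
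\[
\cO_S\longrightarrow f'_*\cO_Z(P)\oplus f'_*\cO_N(P).
\]
A cyclic module over a local ring is indecomposable. Hence $N$ does not meet the fiber over $p$, and we may assume $N=0$.

\smallskip
\noindent\textbf{Step 3.} \emph{Construct the anticanonical model.}
Take a general effective $H'\sim_\bQ H$ with small coefficients, and put $B'=(1-\eta)D+\eta(G+H')$. Then $K_{X'}+B'\sim_\bQ0$. By Step 2, $Z$ is the only divisor with non-positive log discrepancy for $(X',B'+f'^*S_0)$.

Choose an effective $\bQ$-divisor $Q$, supported on exactly the negligible divisors, such that $B'+Q$ has coefficients in $[0,1)$. The pair $(X',B'+Q)$ is klt, its boundary is big over $S$, and $K_{X'}+B'+Q\sim_\bQ Q$. By \cite{BCHM10}, a minimal model program over $S$ ends with a good minimal model $X''$. It contracts only components of $Q$. The transform of $Q$ is semiample over $S$, so it is zero by \eqref{eq:negligible}. Thus $X''$ and $X^\circ$ are isomorphic in codimension one.

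The pair $(X'',B'')$ is klt, with $K_{X''}+B''\sim_\bQ0$ and $B''$ big over $S$. For small $\epsilon>0$, the log canonical model of $(X'',(1+\epsilon)B'')$ over $S$ exists \cite{BCHM10}. It equals
\[
X=\Proj_S\bigoplus_mE_m .
\]
It agrees with $X^\circ$ over $S^\circ$, the divisor $-K_X$ is $f$-ample, and no divisor of $X$ maps to $p$. The pair $(X,B+f^*S_0)$ is crepant to $(X',B'+f'^*S_0)$, so $(X,f^*S_0)$ is plt. In particular $X$ is Cohen--Macaulay and $f^*S_0$ is klt. All fibers have dimension $n$, so $f$ is flat. The statement on heights follows because $\lambda$ commutes with base change.
\end{proof}

\subsection{Existence of stable limits}
Let $(B,0)$ be a smooth pointed curve and $B^\circ=B\setminus\{0\}$. We shrink $B$ around $0$ when needed.

\begin{thm}[Universal closedness]\label{thm:exist}
After a finite base change, every family of non-degenerate stable Fano fibrations over $B^\circ$ extends to a family of stable Fano fibrations over $B$.
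\end{thm}

\begin{proof}
We may assume that the fibers which are not K-stable lie over disjoint sections $p_i$, along which $h$ and $\ell$ take constant values $h_i$ and $\ell_i$. Here $0\le h_i<1/c$ and $\ell_i>0$. Extend $\phi$ to a representable map from a root stack along the $p_i$.

This pointed map is stable. Indeed, if the map to $W$ is constant, then $d=\sum h_i$. If $g=1$, then $d>0$, so there is a marking. If $g=0$, then $cd\ge2$, so there are at least three.

By \cite{AV02} the map extends over $B$ after a base change. Remove the stack structure along the markings, and call the resulting curve $\cC$. Glue $\phi^*\cY$, defined away from the markings, to the given family over $B^\circ$. Glue $\phi^*\cO(-\cE)$ to $\cO$ in the same way. This defines the fibration and $(T,u)$ outside the finite set $\Sigma=\{p_i(0)\}$ of smooth points of $\cC_0$.

The bundles $\lambda$ and $T$ extend across $\Sigma$. So $h_q$ and $\ell_q$ are defined for $q\in\Sigma$ by the orders of $\sigma$ and $s$ on $\cC_0$, and \eqref{eq:degree} holds on $\cC_0$. We have:
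\begin{enumerate}
\item $0\le h_q<1/c$ and $\ell_q>0$ for all $q\in\Sigma$;
\item $\deg_\Gamma\theta>0$ for each component $\Gamma\subset\cC_0$ with $\deg_\Gamma\omega\le0$.
\end{enumerate}
The first holds because $\lambda=\phi^*\lambda+\sum h_ip_i$ and $\theta=\phi^*\theta+\sum\ell_ip_i$. The second holds because such a component contains a marking or is not contracted in $W$.

Suppose that $\cC_0$ has a rational tail $\Gamma$ with $c\deg_\Gamma\lambda<1$. Contract it to a smooth, non-stacky point $q$ of a new special fiber, and replace $\Sigma$ by $(\Sigma\setminus\Gamma)\cup\{q\}$. Nothing changes away from $q$, and the total degrees of $\lambda$ and $\theta$ are constant in the family. So \eqref{eq:degree} gives
\[
h_q=\deg_\Gamma\lambda<1/c,\qquad \ell_q=\deg_\Gamma\theta>0 .
\]
The degree of $\omega$ changes only on the component through $q$. Hence (1) and (2) persist.

Repeat until no such tail remains. Then $\omega+c\lambda$ is nef. If both $\omega+c\lambda$ and $\lambda$ have degree zero on a component, then $T$ has positive degree there by (2). This proves (Stab). By (1), Theorem~\ref{thm:extension} extends the fibration across $\Sigma$ and gives (Fano) and (Sing). Condition (Qmap) holds by construction.
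\end{proof}

\subsection{Separatedness}
\begin{thm}[Separatedness]\label{thm:unique}
Let $\cX_i\to\cC_i\to B$, for $i=1,2$, be families of stable Fano fibrations which are non-degenerate over $B^\circ$. Every isomorphism between them over $B^\circ$ extends uniquely over $B$.
\end{thm}

\begin{proof}
Form \eqref{eq:Delta} on both families with the same general choices. We obtain two families of weighted stable curves which agree over $B^\circ$. So the coarse curves agree; call them $C$.

Let $U\subset C$ be the open set over which both maps $\phi_i$ are defined. The induced maps $U\to W$ agree. The morphism $\cC_i|_U\to U\times_W\cW$ is representable, proper and quasi-finite, and its source is normal. Thus both $\cC_i|_U$ are the normalization of $U\times_W\cW$ in their common part over $B^\circ$. This identifies the twisted curves and the maps $\phi_i$.

The pairs $(T_i,u_i)$ now agree outside finitely many smooth points of the surface, hence everywhere. The normal stacks $\cX_i$ agree outside codimension two, by flatness. They are therefore the $\Proj$ of the same anticanonical algebra. Uniqueness follows from density.
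\end{proof}

\section{Boundedness of stable Fano fibrations}\label{sec:bounded}

\begin{lem}\label{lem:birkar}
Fix $n,v,g$, a positive integer $a$, and $\epsilon>0$. Consider Fano fibrations $X\to C$ over smooth projective curves of genus at most $g$, with general fiber $F$ of dimension $n$ and volume $v$. Those for which $X$ is $\epsilon$-lc and $-K_X+aF$ is nef form a bounded family, and the Cartier index of $K_X$ is bounded.
\end{lem}

\begin{proof}
We may assume $\epsilon<1$. The class $H=-K_X+(a+1)F$ is ample. For a general effective $B\sim_\bQ H$, the pair $(X,B)$ is $\epsilon$-lc and $K_X+B\sim_\bQ(a+1)F$. By \cite[Theorem 1.2]{Bir24}, the total spaces of $\epsilon$-lc log Calabi--Yau fibrations of Fano type are bounded when the base and the degree of $K_X+B$ on it are bounded. So $X$ is bounded, and so is the index of $K_X$ \cite[Lemma 2.24]{Bir19}. Then $H^{n+1}=(-K_X)^{n+1}+(n+1)(a+1)v$ is bounded, and a fixed multiple of $H$ is very ample \cite{Kol93}. Hence the graph of $X\to C$ has bounded degree.
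\end{proof}

\begin{thm}[Boundedness]\label{thm:bounded}
The pairs $(\cX\to\cC,T)$ underlying stable Fano fibrations of non-degenerate type with invariant $\Phi$ form a bounded family, and the Cartier index of $K_{\cX}$ is bounded.
\end{thm}

\begin{proof}
\noindent\textbf{Step 1.} \emph{Singularities.}
Let $\Gamma$ be a component of the normalization of $\cC$, and let $X_\Gamma$ be the coarse space of $\cX\times_\cC\Gamma$. Log discrepancies of horizontal divisors over $X_\Gamma$ are bounded away from zero because $\cM$ is of finite type. Vertical divisors over non-stacky points have log discrepancy at least $1-1/c$, by Proposition~\ref{prop:height}. Near a stacky point, $X_\Gamma$ is a quotient of a K-semistable family by a group of bounded order acting freely in codimension one. Thus $X_\Gamma$ is $\epsilon$-lc for a fixed $\epsilon>0$.

\smallskip
\noindent\textbf{Step 2.} \emph{Non-degenerate fibrations.}
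By \cite[Theorem 1.20]{CP21}, the class $-K_{X/C}+\frac{\delta}{\delta-1}f^*\lambda$ is nef, where $\delta>1$ is the stability threshold of a very general fiber. Since $\delta\ge\delta_0$, Lemma~\ref{lem:birkar} applies. After stratifying a parameter space, we obtain a family of non-degenerate fibrations over a smooth scheme of finite type which contains all the stable ones with invariant $\Phi$.

On this family the sections $s$ are regular and vanish wherever the fiber is not K-stable, by Lemma~\ref{lem:ell}. Consequently:
\begin{itemize}
\item[$(*)$] Let $y$ be a section of a vector bundle on the total curve or the total space of this family, defined over the locus of K-stable fibers. Then $y\otimes s^{\otimes b}$ is regular for $b\gg0$.
\end{itemize}

\smallskip
\noindent\textbf{Step 3.} \emph{Limits.}
Choose $j$ such that $-K_{\cY/\cW}+j\theta$ descends to an ample class on the coarse space of $\cY$. Let $y$ be a tuple of sections generating its $k$-th multiple, and choose $b$ as in $(*)$.

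In a one-parameter degeneration of non-degenerate stable fibrations, the sections $y\otimes s^{\otimes b}$ are regular over $B^\circ$ and over $U$. The rest of the normal total space has codimension two, so they are regular everywhere. On the special fiber they have no common zero over $U$. Therefore
\[
-K_{\cX/\cC}+(j+b)f^*\theta
\]
is non-negative on curves not contracted by $f$. It is also $f$-ample, hence nef.

By Lemma~\ref{lem:ell} and (Stab), we have $\deg_\Gamma\theta\le d$ and $\deg K_\Gamma\le\deg_\Gamma\omega_\cC\le2g-2+cd$. So Lemma~\ref{lem:birkar} applies to all the $X_\Gamma$. In particular the index of $K_\cX$ is bounded, and the degrees of $\lambda$ and $\theta$ on components have bounded denominators.

On a component with $\deg\omega_\cC\le0$, one of $\lambda$ and $\theta$ has positive degree by (Stab). Both are nef of total degree $d$, so the number of such components is bounded. Hence the number of all components is bounded. The stabilizers at the nodes have bounded order, so $\cC$ is bounded.

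The stack $\cX\times_\cC\Gamma$ is the normalized base change of $X_\Gamma$ to $\Gamma$, so it is bounded. The gluing isomorphisms over the nodes vary in spaces of finite type. Finally, $|\epsilon_0\deg_\Gamma T|\le d$, so $T$ is bounded.
\end{proof}

\section{Representability by a Deligne--Mumford stack}\label{sec:stack}

\begin{thm}\label{thm:stack}
There is a reduced proper Deligne--Mumford stack $\Fbar$ whose $S$-points, for reduced $S$, are the families of stable Fano fibrations of non-degenerate type with invariant $\Phi$. The non-degenerate locus is open and dense.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:bounded}, we can fix $m$ such that $L=\cO(-mK_{\cX/\cC})$ is invertible and $f$-very ample, with no higher direct images, for all our fibrations and for $\cY\to\cW$. Put $E=f_*L$.

\smallskip
\noindent\textbf{Step 1.} \emph{Construct a target.}
Let $\mathrm{Hilb}$ be the Hilbert scheme of $\bP^{N_m-1}$ with the Hilbert polynomials of the fibers. Put $G=\GL_{N_m}\times\mathbb G_m$ and $\cB=[\mathrm{Hilb}/G]$, with $\mathbb G_m$ acting trivially. The stack $\cB$ carries a polarized family and a line bundle $T$. By \eqref{eq:KM} it also carries line bundles $k\lambda$ and $k\theta$. The data $(\cY,L,\cO(-\cE))$ give a morphism $\cW\to\cB$.

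The morphism $\cW\to W\times BG$ is representable and cohomologically affine, hence affine. Its algebra is generated by a quotient of $V^\vee\otimes\cO(-jk\theta)$, for some $G$-representation $V$ and some $j$. This gives a section $\tau$ of $V\otimes\cO(jk\theta)$ on $\cW$ which embeds $\cW$ as a closed substack of the total space of that bundle over $W\times BG$.

Replace $\tau$ by $\tau\otimes s^{\otimes b}$, and change $V$ and $j$ accordingly. By $(*)$ we may assume that $\tau$ is regular on every non-degenerate stable fibration with invariant $\Phi$. It is then regular on their limits, as in the proof of Lemma~\ref{lem:ell}.

Let $\cA\to\cB$ be the vector bundle in which $(\sigma,s,u,\tau)$ takes values. The morphism $\cW\to\{s\ne0\}\subset\cA$ is a closed immersion, because it remains one after projecting to $([s],\tau)$. Let $\cH$ be the closure of $\cW$ in $\cA$. It is a quotient stack of finite type, and $\cH\cap\{s\neq0\}=\cW$.

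By Lemma~\ref{lem:poles}, each family as in the statement defines a morphism $\cC\to\cH$. This morphism recovers the family and its Kirwan structure, compatibly with isomorphisms.

\smallskip
\noindent\textbf{Step 2.} \emph{Impose the conditions.}
Maps from twisted curves of genus $g$ to $\cH$ form an algebraic stack, locally of finite type \cite{Ols07,HR19}. Restrict to the open substack where the map is representable, $s$ is non-zero at the nodes and generic points, and $\cX$ is normal over the smooth locus of $\cC$. The non-degenerate stable fibrations with invariant $\Phi$ form a constructible subset. Let $\mathfrak Z$ be its reduced closure.

Over $\{s\ne0\}$ we have an isomorphism $L\simeq\cO(-mK_{\cX/\cC})$. Each closed point of $\mathfrak Z$ is the limit along a smooth curve of non-degenerate stable fibrations. On the total space over that curve, the isomorphism is defined outside codimension two, so it extends. It therefore extends on every closed fiber. Apply Lemma~\ref{lem:poles} to it and to its inverse, on the smooth locus of $\cX\to\mathfrak Z$. We find that $L\simeq\cO(-mK_{\cX/\cC})$ over $\mathfrak Z$.

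The klt condition is now open. Condition (Sing) is open because the order of $\sigma$ is upper semicontinuous. Condition (Stab) says that the degrees of $(\omega+c\lambda,\lambda,T)$ are lexicographically positive on each component, which is also open. These conditions define an open substack $\Fbar\subset\mathfrak Z$ with the required $S$-points. It is of finite type by Theorem~\ref{thm:bounded}. The non-degenerate locus is open, and it is dense by construction.

\smallskip
\noindent\textbf{Step 3.} \emph{Automorphisms and properness.}
An automorphism preserves the stable pair $(C,\Delta)$ of \eqref{eq:Delta}, so there are finitely many possibilities on $C$. A twisted curve has finitely many automorphisms over its coarse space, and $\phi$ has finitely many automorphisms. These determine the action on $\cX$ and $T$. Hence $\Fbar$ is Deligne--Mumford.

The valuative criteria for separatedness and properness may be tested on curves whose generic point lies in a given dense open substack. So Theorems~\ref{thm:exist} and~\ref{thm:unique} show that $\Fbar$ is proper.
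\end{proof}

\section{Projectivity}\label{sec:proj}

Since $\Fbar$ is of finite type, the numbers $a,b$ in \eqref{eq:Delta} can be chosen uniformly. Let $\pi$ be the universal twisted curve. Let $\kappa$ be the Deligne self-pairing of $\omega+a\lambda+b\theta$ on the universal coarse curve. The next result completes the proof of Theorem~\ref{thm:main}.

\begin{thm}
For $N\gg0$, the class $N\kappa-\det R\pi_*E$ descends to an ample $\bQ$-line bundle on the coarse space of $\Fbar$.
\end{thm}

\begin{proof}
Take a finite surjection $S\to\Fbar$ from a normal proper scheme, each of whose components dominates a component of $\Fbar$. It suffices to prove ampleness on $S$.

\smallskip
\noindent\textbf{Step 1.} \emph{The class $\kappa$ is semiample.}
Fix $x\in S$, and choose $\Delta$ as in \eqref{eq:Delta}, general for the fiber over $x$. We may assume that the equations of the $D_i'$ span the system $s$. Let $S_\Delta\ni x$ be the open set over which $(C,\Delta)$ is stable. It maps to the moduli space of stable curves marked by the divisors $D_i$ and $D_i'$, on which $\kappa$ is ample \cite[Theorem 1.1]{PX17}. Pull back a very ample linear system. We claim that it extends to $S$, with base locus $S\setminus S_\Delta$.

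This is the one-dimensional case of the minimizing property in \cite{WX14,IZ26}; we recall the proof. Take a smooth curve germ mapping to $S$ whose general point lies in $S_\Delta$ and parametrizes a smooth curve. After base change, let $(C^s,\Delta^s)$ be the stable extension. On the normalized graph of $C\dashrightarrow C^s$, let $P$ and $P^s$ be the pullbacks of the two log canonical divisors, and put $Q=P-P^s$. The coefficients of $Q$ are
\[
A_{C^s,\Delta^s+C^s_0}-A_{C,\Delta+C_0}.
\]
They are non-negative on the components of $C_0$, and $-Q$ is nef over $C$. So $Q\ge0$ by the negativity lemma. The vanishing order of the linear system is a positive multiple of $Q\cdot(P+P^s)$, and $P+P^s$ is relatively ample. Thus the order is non-negative, and it is zero only if $(C,\Delta)=(C^s,\Delta^s)$. The claim follows because $S$ is normal.

Hence $\kappa$ is semiample. Let $\psi\colon S\to S'$ be the associated contraction. The claim also shows that the fiber of $\psi$ through $x$ lies in $S_\Delta$, and that the marked curve has constant moduli along it.

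\smallskip
\noindent\textbf{Step 2.} \emph{The maps $\phi$ are constant on the fibers of $\psi$.}
Let $B$ be the normalization of a component of that fiber. We replace $B$ by finite normal covers when needed. We may assume that the coarse curve is $C_0\times B$ and that the $D_i'$ are constant. The ratios of the sections $s$ are regular on $\{q\}\times B$ for general $q$, so they are constant there. Thus the map to $W$ is independent of the point of $B$, and so is the base divisor of $s$.

Choose a finite set $Z\subset C_0$ of smooth points which contains the base points and makes $(C_0,Z)$ stable. Over the generic point of $B$, the map $\phi$ extends to a twisted stable map marked by $Z$. Its coarse map is constant. By the quasi-finiteness recalled in \S\ref{ss:kirwan}, it is itself constant after a finite cover.

Since $B$ is normal and $\cW$ has finite diagonal, $\phi$ is then constant on $(C_0^{\mathrm{sm}}\setminus Z)\times B$. It therefore extends to a family of twisted stable maps over all of $B$. This family is generically constant, hence constant by separatedness.

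\smallskip
\noindent\textbf{Step 3.} \emph{The class $-\det R\pi_*E$ is $\psi$-ample.}
By Step 2, the bundle $E$ is identified with a constant bundle $E_0$ away from $Z\times B$. For $j\gg0$ we have
\[
E_0(-jZ)\subset E\subset E_0(jZ).
\]
The second inclusion is injective on each fiber, so its cokernel is flat over $B$. We obtain a morphism from $B$ to a Grassmannian of quotients of $H^0\big(E_0(jZ)/E_0(-jZ)\big)$. The Pl\"ucker bundle pulls back to $-\det R\pi_*E$.

This morphism is finite. Indeed, the lattice $E$ determines $\cX$ as the closure of $\phi^*\cY$ in $\bP(E)$, and so it determines $\lambda$. The base divisor of $s$ determines the extension $\theta$ of $\phi^*\theta$. Together these determine $T$ and $u$. So points of $B$ with the same image give isomorphic objects, and $B\to\Fbar$ is finite.

Thus $-\det R\pi_*E$ is ample on every fiber of $\psi$, and hence is $\psi$-ample. Since $\kappa$ is the pullback of an ample class on $S'$, the theorem follows.
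\end{proof}

\section{Log Calabi--Yau fibrations over surfaces}\label{sec:surfaces}

\begin{defn}\label{def:flat}
Let $(X,\gamma D)\to Z\to B^\circ$ be a family of log Calabi--Yau fibrations. A \emph{flat limit} is an extension $(\cX,\gamma\cD)\to\cZ\to B$ such that:
\begin{enumerate}
\item $\cZ\to B$ is a proper, locally stable family of Deligne--Mumford stacks;
\item $\cX\to\cZ$ is flat and projective, and $\cD$ is $\bQ$-Cartier and ample over $\cZ$;
\item $(\cX,\gamma\cD)\to B$ is locally stable;
\item for $0<\epsilon\ll1$, the family $(\cX,(\gamma+\epsilon)\cD)\to\cZ$ is KSBA-stable over the generic points of $\cZ_0$.
\end{enumerate}
\end{defn}

\subsection{The example}
Let $I\subset\mathrm{SL}_2$ be the binary icosahedral group, which is perfect. Let $P,Q,R$ be squarefree $I$-invariant binary forms of degrees $12$, $20$ and $120$. Their zeros are the vertices, the face centers, and two general orbits, respectively.

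Use coordinates $(z_0:z)$ on $\bP^2$, where $z=(z_1,z_2)$, and $w=(w_1:w_2)$ on $\bP^1$. Put $z\wedge w=z_1w_2-z_2w_1$ and $\gamma=2/33$. Let $D_t$ be the divisor
\[
(z\wedge w)\,P(w)\,\Big(z_0^{120}(z\wedge w)^{20}+t\,Q(z)Q(w)\big(z_0^{120}-R(z)\big)\Big)=0 .
\]
It has bidegree $(141,33)$, so $K+\gamma D_t$ is the pullback of an ample class on $\bP^2$. It is invariant under $\Gamma=I\cdot\mu_{120}\subset\GL_2$, acting linearly on $z$ and projectively on $w$. This group fixes the point $x=(1:0:0)$.

The divisor $D_\infty$ is reduced and has multiplicity at most $4$ away from $\{x\}\times\bP^1$. After blowing up that curve, the crepant boundary of $\gamma D_\infty$ has exceptional coefficient $21\gamma-1=9/33$. Its multiplicity along the exceptional divisor is at most $15/33$ at every point. So the pair is klt for $t=\infty$, and hence for general $t$. For general $t$ the divisor $D_t$ is reduced and has no vertical component. We take this family over a punctured neighborhood of $t=0$.

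\subsection{Non-existence of flat limits}
\begin{proof}[Proof of Theorem~\ref{thm:surfaces}]
Suppose that a $\Gamma$-equivariant flat limit exists after a base change. After a further base change, the constant section $x$ extends to $\cZ$. Let $\widehat Z$ be the spectrum of the completed local ring of an \'etale chart at the special point of this section.

The generic stabilizer along the section is trivial. So $\Gamma$ acts on $\widehat Z$ and on the pullback of $(\cX,\cD)$, and it fixes the lifted section. At the generic point of the section, it acts on the normal space by the given representation. The action on $\widehat Z$ is therefore faithful. By linearization, so is the action on the special fiber $\widehat Z_0$.

\smallskip
\noindent\textbf{Step 1.} \emph{The germ $\widehat Z_0$ is smooth.}
We use the classification of semi-log canonical surface singularities \cite[\S4]{KSB88}, \cite[\S4.1]{KM98}. Note that a finite group which acts faithfully on a normal surface germ and preserves a curve branch is solvable.

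Suppose that $\widehat Z_0$ is not normal. Join two conductor branches of the normalization if they lie on the same component or are glued to each other. The resulting graph is a path or a cycle, so the perfect group $I$ acts trivially on it. Then $I$ acts trivially on each component, a contradiction.

Suppose that $\widehat Z_0$ is normal and singular. The dual graph of its minimal resolution is a cycle or a tree with valences at most $4$. Its automorphism group is solvable, so $I$ acts trivially on it. If the exceptional locus had a node, $I$ would fix the node and its branches. If it were an elliptic curve, $I$ would again be solvable. So it is one smooth rational curve, and $\widehat Z_0$ has type $\frac1k(1,1)$.

This germ has a $\bQ$-Gorenstein smoothing, so $k=2$ or $k=4$ \cite[Proposition 3.10]{KSB88}. Lifting the action to the smooth cover and linearizing embeds $I$ in $\GL_2/\mu_k$. For even $k$ the commutator subgroup of this group is $\PGL_2$, which does not contain $I$. Hence $\widehat Z_0$ is smooth.

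We can now write $\widehat Z=\Spec\bC[[y_1,y_2,\varpi]]$, where $\varpi$ is a parameter on $B$, the section is $y=0$, and $\Gamma$ acts on $y$ as it does on $z$.

\smallskip
\noindent\textbf{Step 2.} \emph{The fibration over $\widehat Z$ is a product.}
Consider a stable rational curve with $33$ points of weight $\gamma+\epsilon$. Each tail needs at least $17$ points, so the curve is irreducible. Thus $\cX$ is a $\bP^1$-bundle over an open set $V\subset\widehat Z$ whose complement has codimension at least two. By flatness, the complement of its preimage also has codimension at least two. It follows that $-K_\cX\sim_\bQ\gamma\cD$ over $\widehat Z$.

By flatness again, the direct image of $\cO(-mK_\cX)$ is free for large divisible $m$. Over $V$, the $\bP^1$-bundle reduces its structure group to $\PGL_2\subset\GL_{2m+1}$. The quotient $\GL_{2m+1}/\PGL_2$ is affine, so the reduction extends over $\widehat Z$. Comparing anticanonical algebras shows that $\cX|_{\widehat Z}$ is a $\bP^1$-bundle.

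Finite groups are linearly reductive, so this bundle is equivariantly isomorphic to $\widehat Z\times\bP^1$ with a constant action on $\bP^1$. Representations of finite groups are rigid, so this is the given action.

\smallskip
\noindent\textbf{Step 3.} \emph{The special fiber is not log canonical.}
Choose a semi-invariant equation $F(y,\varpi;w)$ for $\cD$. Its order along $y=0$ is $21$. By the action of $\mu_{120}$, all its other terms have degree at least $141$ in $y$.

Over the generic point of the section, the new and old coordinates differ by changes which commute with $I$. These changes are scalar on the normal space and trivial on $\bP^1$. Hence the part of $F$ of degree $21$ is
\[
\beta\,(y\wedge w)P(w)\big((y\wedge w)^{20}+t\,Q(y)Q(w)\big)
\]
for some $\beta\in\bC((\varpi))$. Since $F$ has integral coefficients, $\beta\in\bC[[\varpi]]$. Therefore
\[
F|_{\varpi=0}=\beta(0)\,(y\wedge w)^{21}P(w)+(\text{terms of degree}\ge141\text{ in }y).
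\]
Blow up $y=0$ in the special fiber. Take the monomial valuation with weight $1$ on the exceptional divisor and weight $3$ on the strict transform of $y\wedge w=0$. Its log discrepancy on $\widehat Z_0\times\bP^1$ is $5$. It takes the value $4$ on $y\wedge w$, and so at least $84$ on $F|_{\varpi=0}$. Since $84\gamma=168/33>5$, this contradicts Definition~\ref{def:flat}(3).

\smallskip
\noindent\textbf{Step 4.} \emph{Consequences for moduli.}
Let $\mathfrak M$ be a stack as in the second part of the theorem. Our family with its action is a morphism $B^\circ\to\mathrm{Hom}(B\Gamma,\mathfrak M)$. It suffices to extend this morphism after a base change, because that would give an equivariant flat limit.

If $\mathfrak M$ is proper and Deligne--Mumford, then $\mathrm{Hom}(B\Gamma,\mathfrak M)$ is finite over it, and the extension exists. In the other case, $\mathrm{Hom}(B\Gamma,\mathfrak M)$ is affine over $\mathfrak M$, so it has a good moduli space. \'Etale locally on its good moduli space, $\mathfrak M=[Y/G]$ with $Y$ affine and $G$ reductive \cite{AHR20}. The Hom stack is then a finite disjoint union of stacks $[Y^{\rho(\Gamma)}/Z_G(\rho)]$, indexed by conjugacy classes of homomorphisms $\rho\colon\Gamma\to G$. Their good moduli spaces are finite over $Y/\!\!/G$ by \cite{Lun75}. So $\mathrm{Hom}(B\Gamma,\mathfrak M)$ has a proper good moduli space, and the extension exists by \cite[Theorem A.8]{AHH23}.
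\end{proof}

\end{document}
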